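\documentclass[conference]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\mF}{{\mathbb F}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cX}{{\cal X}}
\newcommand{\cZ}{{\cal Z}}
\newcommand{\ba}{{\bf a}}
\newcommand{\e}{{\bf e}}
\newcommand{\bu}{{\bf u}}
\newcommand{\bv}{{\bf v}}
\newcommand{\x}{{\bf x}}
\newcommand{\by}{{\bf y}}
\newcommand{\bz}{{\bf z}}
\newcommand{\un}{{\bf 1}}
\newcommand{\Ic}{I_{\rm c}}

\begin{document}
\title{The Optimal Rate of Fault-Tolerant Quantum Memories at Low Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A quantum memory has to extract its error syndromes with the same noisy qubits that it protects. We determine, to leading order, the fraction of qubits that this costs. If gates act on two qubits and every qubit fails with probability $p$ in every time step, the optimal rate is $1-(2+o(1))\,p\log_2^2(1/p)$, whereas the quantum capacity of the noise is $1-(1+o(1))\,p\log_2(1/p)$. The upper bound covers all codes and all adaptive circuits. It is attained by a CSS-type construction that borrows its ancillas from other memories and measures only a random hash of the syndrome. The same overhead suffices for universal computation.
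\end{abstract}

\section{Introduction}
The circuits that measure error syndromes are as noisy as the data. Syndrome-measurement (SM) codes \cite{ALB14} and data-syndrome (DS) codes \cite{Fuji14,ALB16} describe what this costs when all stabilizers are measured at one instant. In \cite{ALB16}, Ashikhmin, Lai, and Brun proved Hamming-type bounds in that setting. They also named two effects that it leaves out: errors accumulate while the syndrome is being measured, and heavy stabilizers are hard to measure. We take both into account and ask for the best rate $k/n$ that any noisy circuit can maintain.

Let $p$ be the error rate and $\ell=\log_2(1/p)$. With perfect and instantaneous error correction the answer is the quantum capacity $1-(1+o(1))p\ell$ \cite{BDSW96,LLS18}. With noisy circuits the rate is known to approach $1$ as $p\to0$ \cite{Got14,FGL18}. Fawzi, M\"uller-Hermes, and Shayeghi \cite{FMS22} asked for the fundamental limit as a function of the noise. They proved that the rate is at most the quantum capacity, even if arbitrary operations are allowed between noise layers. Bounds on a storage capacity that also charges for gates are given in \cite{NCV24}. The dependence on storage time and accuracy is found in \cite{BHT26,BHKT26}, up to constant factors.

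To our knowledge, it was open whether two-qubit gates can reach the quantum capacity. We show that they cannot, and that the optimal redundancy is $(2+o(1))p\ell^2$. The formula has a simple reading. The noise creates $p\ell$ bits of entropy per qubit and step. A qubit that carries away one of these bits must check about $1/p$ others. It needs $\ell$ steps to spread over them and $\ell$ more steps to be collected.

We first define the model and state the result. We then prove the upper bound on the rate for unrestricted memories. Next we construct random SM codes that read a syndrome from borrowed qubits, and CSS-type gadgets that can work with such qubits. Finally, we combine the two and attain the bound.

\section{Memories with Data and Syndrome Errors}
Logarithms are binary, and $p$ is always assumed to be sufficiently small.

A \emph{memory} has $n$ qubits and runs in steps. A step consists of operations on disjoint sets of qubits. An operation is either a unitary gate on any one or two qubits, or a \emph{measurement}, in which one qubit is measured in an orthonormal basis and then prepared in a pure state. A noiseless classical controller chooses the operations as a function of the \emph{record}, that is, of its private random bits and all earlier outcomes. After each step every qubit, idle or not, suffers $X$, $Y$, or $Z$ with probability $p/3$ each.

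A noiseless encoder loads $k$ qubits before the first step. A noiseless decoder, which sees the record, recovers them after step $T$. The \emph{error} $\epsilon$ is one minus the entanglement fidelity. The \emph{storage capacity} $C(p)$ is the supremum of all $R$ such that, for every $T$, there are memories with $k/n\ge R$ and arbitrarily small error.

Our constructions tolerate more general noise. A \emph{location} is a pair (qubit, step). Noise has \emph{strength} $p$ if the random set $\cF$ of faulty locations is independent of the controller's random bits and
$$
\Pr(\cF\supseteq W)\le p^{|W|}\quad\mbox{for all }W.
$$
Operations that contain a faulty location act arbitrarily and may report wrong outcomes. Depolarizing noise is a special case.

In a \emph{Clifford memory} all gates are Clifford gates, all measurements and preparations are in the $X$ or $Z$ basis, and the circuit depends only on the random bits. Pauli corrections are tracked by the controller and applied by the decoder. A \emph{Pauli fault} is a Pauli operator after a gate, or a pair of them before and after a measurement, so there are at most $16$ per location. The memory \emph{fails} on given $\cF$ and random bits if some Pauli faults on $\cF$ can lead to a wrong output. If it does not fail, then by linearity it corrects arbitrary faults on $\cF$.

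Let $\delta(p)$ be the infimum of all $\delta$ with the following property. For every $\alpha$ and all large $n$ there is a Clifford memory with $k\ge(1-\delta)n$ that, for every $T$ and all noise of strength $p$, fails with probability at most $Tn^{-\alpha}$. Clearly $1-C(p)\le\delta(p)\le1$.

\begin{theorem}\label{thm:main}
As $p\to0$,
$$
2p\ell^2-O(p\ell\log\ell)\le 1-C(p)\le\delta(p)\le(2+o(1))\,p\ell^2 .
$$
\end{theorem}

\section{Upper Bounds on Unrestricted Memories}
In this section the code may be degenerate or nonadditive, and the circuit may be non-Clifford and adaptive. It is known that entropy accumulates in noisy unitary circuits \cite{ABIN96}. We show that a memory of high rate is unitary on most qubits for about $\ell$ steps before and after any given moment.

Let $A$ denote the $n$ qubits, and let $R$ be maximally entangled with the $k$ logical qubits. The coherent information of a state of $RA$ is $\Ic=S(A)-S(RA)$. Fix $\theta$ with $p\le\theta\le1/8$ and put
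$$
g=p\log\frac1{8\theta}.
$$

\begin{lemma}\label{lem:gain}
For any state of $RA$, depolarizing noise on $q$ qubits of $A$ raises $S(RA)$ by at least $g\,(q-2(n-\Ic)/\theta)$.
\end{lemma}
\begin{proof}
Let $E$ purify $RA$. Apply the noise to $A_1,\ldots,A_q$ in turn, with environments $E_1,\ldots,E_q$. Just before the $i$th application put $E'=EE_1\cdots E_{i-1}$ and $\eta_i=1-S(A_i|E')\ge0$. By data processing, $\eta_i\le1-S(A_i|EA_1\cdots A_{i-1})$, where the right side refers to the initial state and is nonnegative for all $i\le n$. Hence
$$
\sum_i\eta_i\le n-S(A|E)=n-S(R)+S(RA)\le2(n-\Ic),
$$
because $S(R)\ge\Ic$ and $S(RA)\le n-\Ic$. So $\eta_i>\theta$ for at most $2(n-\Ic)/\theta$ indices. The noise never lowers $S(RA)$, and it remains to show that it adds at least $g$ when $\eta_i\le\theta$.

The number $\eta_i$ is the relative entropy between the state of $A_iE'$ and the product of the maximally mixed qubit with the state of $E'$. Their squared fidelity is therefore at least $2^{-\eta_i}\ge1-\theta$. By Uhlmann's theorem, an operation on the rest of $RA$ produces a qubit that forms a fixed Bell state with $A_i$ with probability at least $1-\theta$.

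Test for this Bell state after the noise. Given any nontrivial Pauli error, the test fails with probability at least $1-\theta$. Overall it fails with probability at most $p+\theta\le2\theta$. The entropy increase equals the Holevo information about the Pauli error, so it is at least the mutual information between the error and the test. This is at least $p[(1-\theta)\log\frac1{2\theta}-1]\ge g$.
\end{proof}

For a memory with error $\epsilon$ define $\rho$ by
$$
(1-\rho)n=(1-2\epsilon)k-H(\epsilon),
$$
where $H$ is the binary entropy function.

\begin{theorem}\label{thm:upper}
For every positive integer $\tau\le T/2$,
\begin{equation}\label{eq:upper}
\rho\ge g\left(2\tau-3\cdot2^\tau\rho-4\tau\rho/\theta\right).
\end{equation}
\end{theorem}
\begin{proof}
Twirling the output state to an isotropic state shows, by convexity, that its coherent information is at least $(1-\rho)n$. Below, all entropies are conditioned on the record, and a bar denotes the average over records. By data processing,
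\begin{equation}\label{eq:Ic}
n-\overline{\Ic}\le\rho n\quad\mbox{at every moment.}
\end{equation}
Let $\sigma$ be the value of $\overline{S(RA)}$ at time $t_0=T-\tau$. We bound $\sigma$ from both sides.

\emph{The past.} Fix the record up to time $t_0$. This fixes all operations so far and the value $I_0$ of $\Ic$ at time $t_0$. Call a location $(i,t)$ with $t_0-\tau<t\le t_0$ \emph{quiet} if its forward light cone contains no measurement of the steps $t+1,\ldots,t_0$. If a gate has one quiet input, then all its inputs and outputs are quiet. So these gates and the noise at quiet locations can be commuted past all other operations. The state at time $t_0$ thus arises from some state $\omega$ by a noisy unitary circuit. The state $\omega$ and all intermediate states of this circuit have $\Ic\ge I_0$.

Call a measurement \emph{terminal} if the location that follows it is quiet. Terminal measurements act on distinct qubits, and these qubits are pure in $\omega$. Their number is at most $n-S(A)_\omega\le n-I_0$. Every location that is not quiet has a terminal measurement in its light cone, namely a latest one. Hence at most $2^j(n-I_0)$ locations at time $t_0-j$ are not quiet. We apply Lemma~\ref{lem:gain} to each layer, average, and use (\ref{eq:Ic}):
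\begin{equation}\label{eq:past}
\sigma\ge gn\sum_{j=0}^{\tau-1}\left(1-2^j\rho-2\rho/\theta\right).
\end{equation}

\emph{The future.} Here we use a potential similar to the one used for classical feedback in \cite{DQSW19}. Let $E$ purify $RA$ for each record and collect all later noise. Start with $A'=A$ at time $t_0$. In each step, once the controller has chosen the operations, remove from $A'$ every qubit that is about to be measured or to interact with a qubit outside $A'$. After step $T$ remove the remaining qubits. The quantity $\Psi=\overline{S(RA'|E)}$ changes as follows.
\begin{itemize}
\item Removing a qubit from $A'$ raises $S(RA'|E)$ by at most $1$. There are $n$ removals in all.
\item Gates act inside $A'$ or outside $A'$, and do not change $\Psi$.
\item Measurements act outside $A'$. By concavity of the conditional entropy they do not raise $\Psi$.
\item Noise on $A'$ preserves $S(RA'E)$ and raises $S(E)=S(RA)$. So it lowers $\Psi$ by at least the amount in Lemma~\ref{lem:gain}.
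\item Noise outside $A'$ only enlarges $E$. By strong subadditivity it does not raise $\Psi$.
\end{itemize}
At the start $\Psi=-\sigma$. At the end $\Psi=\overline{S(R|E)}=\overline{\Ic}\ge(1-\rho)n$.

Measured qubits are pure until the noise acts. So by (\ref{eq:Ic}) a step contains at most $\rho n$ measurements on average. Gates at most double $A\setminus A'$, and its expected size in step $t_0+j$ is at most $2^j\rho n$. Therefore
\begin{equation}\label{eq:future}
\rho n\ge\sigma+gn\sum_{j=1}^{\tau}\left(1-2^j\rho-2\rho/\theta\right).
\end{equation}
Together, (\ref{eq:past}) and (\ref{eq:future}) give (\ref{eq:upper}).
\end{proof}

\subsection{Arbitrary Connectivity}
Choose $\theta=p\ell^3$ and $\tau=\lfloor\log(1/\theta)\rfloor$. If $\rho\le2p\ell^2$, then (\ref{eq:upper}) gives
$$
\rho\ge p(\tau-3)(2\tau-9)=2p\ell^2-O(p\ell\log\ell).
$$
Since $\rho-(1-k/n)\to0$ as $\epsilon\to0$, this proves the first inequality of Theorem~\ref{thm:main}. It already holds for $T\ge2\ell$.

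\subsection{Lattices}
Geometric locality costs more. (See \cite{BFS23} for entropic bounds of a different kind, in terms of the logical error rate.)
\begin{corollary}
If gates may join only neighboring sites of ${\mathbb Z}^D$, the storage capacity is at most $1-\Omega((p\ell)^{D/(D+1)})$.
\end{corollary}
\begin{proof}
In (\ref{eq:past}) we may replace $2^j$ by $(2j+1)^D$, and $\sigma\le\rho n$ by (\ref{eq:Ic}). Put $\rho_0=(p\ell)^{D/(D+1)}$ and $\theta=8\rho_0$, and take the largest $\tau$ with $(2\tau+1)^D\rho_0\le1/4$. If $\rho\le\rho_0$, we get $\rho\ge g\tau/2=\Omega(\rho_0)$.
\end{proof}

\section{Random SM Codes}\label{sec:SM}
A qubit that we prepare and measure is \emph{clean}, and is lost for storage. A \emph{borrowed} qubit arrives in an unknown state and must be given back in that state \cite{Bar95}. In this section we find the error on borrowed qubits using few clean ones. We combine coherent parity checks \cite{CPC18} with random hashing \cite{BDSW96}.

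We need a way to multiply small probabilities. Consider an event that depends only on a set of locations and random bits, called its \emph{support}. Suppose that its probability given $\cF$ is bounded by a multilinear polynomial with nonnegative coefficients in the fault indicators of these locations. If the value of the polynomial at $(p,\ldots,p)$ is at most $q$, we say that the event has \emph{cost} $q$.

Costs add under unions. Multiplying the polynomials shows that $j$ events of cost $q$ with disjoint supports occur together with probability at most $q^j$. A greedy choice of disjoint supports then gives the following fact.
\begin{itemize}
\item[($*$)] If events have cost $q$ and each support meets at most $c$ supports, then the set of events that occur has strength $q^{1/c}$.
\end{itemize}
If $x$ is the number of faults among $\Lambda$ locations and $j\le t$, the indicator of $x\ge t$ is at most ${x\choose j}/{t\choose j}$. So this event has cost
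\begin{equation}\label{eq:count}
\left(p\Lambda/(t-j+1)\right)^j.
\end{equation}

A \emph{loan} is a fixed Clifford circuit that receives a set $B$ of $b$ borrowed qubits and, without faults, acts on $B$ as the identity. Pauli faults in the loan leave a Pauli error on $B$. Let $P_1,\ldots,P_{2b}$ be the $Z$ and $X$ operators of the qubits of $B$. We write the error as $\e\in\mF_2^{2b}$, with $e_j=1$ if it anticommutes with $P_j$.

Fix $\beta>0$. Suppose that the loan lasts $d=O(\ell)$ steps and has at most $\mu/p$ locations, where
\begin{equation}\label{eq:loan}
\ell^4\le\mu\le\ell^6,\qquad b\le p^{-1+\beta/2}.
\end{equation}
Put $m=\lceil\mu(\ell+\sqrt\ell)\rceil$ and choose $\ba_1,\ldots,\ba_m\in\mF_2^{2b}$ uniformly at random. Take $m$ clean qubits $y_h$ and an $m\times2b$ array of further borrowed qubits $w_{hj}$. Define two circuits.
\begin{itemize}
\item PARITY adds $\sum_ja_{hj}w_{hj}$ to $y_h$, for all $h$ in parallel. A binary tree of CNOTs accumulates the sum in place, one CNOT adds the root to $y_h$, and the tree is undone.
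\item TAP flips column $j$ of the array when $P_j=-1$, first for all $Z$ operators and then for all $X$ operators. It does so by a controlled flip of $w_{1j}$, conjugated by a CNOT tree of depth $\lceil\log m\rceil$ on the column.
\end{itemize}
We run
$$
\mbox{PARITY},\quad\mbox{TAP},\quad\mbox{the loan},\quad\mbox{TAP}^{-1},\quad\mbox{PARITY}.
$$
Everything here except the loan is the \emph{SM circuit}. Each $y_h$ is prepared in $|0\rangle$ just before its first CNOT and measured just after its second. So it is in use for
\begin{equation}\label{eq:life}
2\log b+O(\log m)+d\le2\ell+d
\end{equation}
steps. The \emph{tap locations} of a qubit of $B$ are the locations of the SM circuit on this qubit and on its two columns, from the start of TAP to the end of TAP$^{-1}$. There are $\ell^{O(1)}$ of them.

\begin{theorem}\label{thm:SM}
For every $K$ there is an estimate $\widehat\e$, computed from the outcomes $\by$, such that the following holds outside a \emph{failure} event of cost $p^K$.
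\begin{enumerate}
\item $\widehat\e$ agrees with $\e$ on every qubit of $B$ whose tap locations are free of faults.
\item After a Pauli correction, a borrowed qubit is in error only if there is a fault in one of $\ell^{O(1)}$ locations of the SM circuit. These are determined by the qubit and the $\ba_h$.
\end{enumerate}
\end{theorem}
\begin{proof}
Without faults all gates on the borrowed qubits cancel and $\by={\bf 0}$. Conjugating the error $\e$ by TAP gives the same error on $B$, together with bit flips $\e$ on every row of the array. A fault at a tap location affects only one qubit of $B$ and its two columns. Any other fault of the SM circuit affects only one row and its $y_h$. Hence
$$
y_h=\ba_h\cdot\bu_h+z_h .
$$
Here $\bu_h$ is $\e$ plus the flips caused in row $h$ by tap faults, and it does not depend on $\ba_1,\ldots,\ba_m$. The weight of $\bz$ is at most the number of the other faults in the SM circuit.

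Let $t=\lceil(1+2/\ell)\mu\rceil$. By (\ref{eq:count}) with $j=\lceil\mu/\ell\rceil$, having more than $t$ faults in the loan has cost $2^{-\ell^2}$. The SM circuit has $O(bm\ell)\le p^{-1+\beta/3}$ locations. So for a constant $f_0=f_0(\beta,K)$, having more than $f_0$ faults in it has cost $p^{K+1}$. We count both events as failures.

A \emph{pattern} consists of at most $t$ Pauli faults in the loan, at most $f_0$ Pauli faults at tap locations, and a vector $\bz$ of weight at most $f_0$. It determines an array $\bu$ and outcomes $\by$. Two fixed patterns whose arrays differ in $i$ rows give the same outcomes with probability at most $2^{-i}$. We use this twice.

First, the number of pairs of patterns in which the first has its faults in $\cF$ is at most
$$
16^t(16\mu/p+1)^t\,p^{-O(1)}=2^{\mu(\ell+O(\log\ell))}.
$$
So, except with probability $2^{-\mu}$, every such pair with equal outcomes has arrays that agree in some row.

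Second, if two arrays agree in some row, the two errors $\e,\e'$ agree outside the at most $2f_0$ qubits with tap faults. This leaves $p^{-O(1)}$ possibilities for $(\bu+\bu',\bz+\bz')$. So, except with probability $p^{-O(1)}2^{-m/2}$, all such pairs with equal outcomes agree in more than half of the rows. We count these two exceptions as failures too.

The decoder takes any pattern that gives the observed outcomes, and lets $\widehat e_j$ be the majority of column $j$ of its array. A true column without tap faults is constant and equal to $e_j$. This proves the first claim.

Correct $B$ and every row of the array by $\widehat\e$. Apart from tap faults, only a fault in row $h$ or on $y_h$ can then leave an error on $w_{hj}$. Such a fault must touch the $X$ or $Z$ operator of $w_{hj}$, propagated to the time of the fault. In the tree, $X$ spreads only along the path to the root and to $y_h$, and $Z$ spreads only to the children of $w_{hj}$. These are $O(\ell)$ qubits during $O(\ell)$ steps, which proves the second claim.
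\end{proof}

\section{CSS-type DS Gadgets}\label{sec:CSS}
We now need fault-tolerant gadgets that do not alter their ancillas. We use a product code and decode one factor while the other protects the data. This idea appears in \cite{Spi96,JO19}, and the analysis by gadgets follows \cite{AGP06}. In this section the ancillas are still clean.

\subsection{Product Blocks}
Let $s=2^\kappa$ and index $s$ qubits by the subsets of $\{1,\ldots,\kappa\}$. Let $U$ be the Reed--Muller encoding circuit, whose $i$th step applies a CNOT from $I\cup\{i\}$ to $I$ for every $I\not\ni i$. It is an involution and acts on $X$ errors by
$$
(U\x)_I=\sum_{J\supseteq I}x_J .
$$
Fix a constant $f$, put $r=20f$, and let
$$
\cZ=\{I:|I|\le r\},\qquad\cX=\{I:|I|\ge\kappa-r\}.
$$
Let $\cA=\cZ\cup\cX$ and let $\cL$ be the set of remaining indices. Note that $|\cA|\le2(\kappa+1)^r$.

A \emph{block} is an $s\times s$ array of qubits. Before encoding, the entries in $\cL\times\cL$ are logical qubits and the others are ancillas. Ancillas in $(\cL\cup\cX)^2$ are prepared in $|+\rangle$ and measured in the $X$ basis. The others are prepared in $|0\rangle$ and measured in the $Z$ basis. In \emph{row form} only the rows in $\cL$ are present, each encoded by $U$. \emph{Column form} is the transpose. A \emph{switch} from row form to column form has four stages:
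\begin{enumerate}
\item bring in the rows in $\cA$ and apply $U$ to each of them;
\item apply $U$ to every column;
\item apply $U$ to every row;
\item apply $U$ to the columns in $\cA$, then release and measure them.
\end{enumerate}
The switch back is the transpose. Row and column encodings commute, so in the unencoded picture a switch only brings in and releases ancillas. An ancilla leaves in the switch in which it entered or in the next one.

We describe errors in the unencoded picture. Complementing all index sets exchanges $X$ and $Z$, so we treat only $X$ errors. We keep only their part on $(\cL\cup\cZ)^2$ and write it as a binary matrix, with zeros at absent entries. Let $\un_I$ denote a unit vector. A vector is \emph{simple} if it is the restriction to $\cL\cup\cZ$ of some $U\un_I$, or of some $\un_I$ with $I\in\cA$. An error is \emph{elementary} if it equals $\x\bv^T$ or $\bv\x^T$, with $\x$ simple and $\bv$ arbitrary.

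Every fault causes one elementary error. A fault in stage 2 lies in one column $J$ while all rows are encoded, and gives $\bv(U\un_J)^T$. The same form results from a fault on an idle encoded row. A fault on an entering row $I\in\cA$ gives $\un_I\bv^T$. The other cases are transposes, and a wrong outcome is an error on a released ancilla.

\begin{lemma}\label{lem:dist}
A sum of at most $10f$ elementary errors that vanishes outside $\cL\times\cL$ is zero.
\end{lemma}
\begin{proof}
We first show that a sum of at most $10f$ simple vectors that vanishes on $\cZ$ is zero. Write it as the restriction of $U\x+\x'$, where $\x$ and $\x'$ have weight at most $10f$ and $\x'$ is supported on $\cA$. Then $U\x$ has at most $10f$ nonzero entries in $\cZ$.

Suppose that the support of $\x$ contains a set of size greater than $r$, and take such a set $J$ that is maximal under inclusion. Choose $I_0\subseteq J$ with $|I_0|<10f$ that lies in no other member of the support. Then $(U\x)_I=1$ whenever $I_0\subseteq I\subseteq J$. At least $r-|I_0|+1>10f$ of these sets are in $\cZ$, a contradiction. So $\x$ and $U\x$ are supported on $\cZ$, and the sum is zero.

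Now let $V$ and $V'$ be the spans of the simple vectors that occur as left and as right factors. Neither contains a nonzero vector supported on $\cL$. So for $J\in\cL$ there is a linear functional that vanishes on $V'$ and equals coordinate $J$ on vectors supported on $\cL$. Applying it to the rows of the sum shows that column $J$ lies in $V$. This column is supported on $\cL$, hence it is zero.
\end{proof}

\subsection{Simulation of CSS Circuits}
A \emph{CSS circuit} is a fixed circuit of idle gates, CNOTs, and $X$ or $Z$ measurements that prepare $|0\rangle$ or $|+\rangle$. Replace each of its qubits by a block. An operation applied transversally in row form acts in the same way on every unencoded qubit. So the blocks run $|\cL|^2$ copies of the circuit.

A \emph{cycle} consists of one step in row form, a switch, $\Delta=O(\ell)$ idle steps, and a switch back. The \emph{gadget} of an operation consists of $2f+1$ cycles, with the transversal operation in its first step. It is \emph{good} if it contains at most $f$ faults.

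\begin{lemma}\label{lem:sim}
There is a decoder for which, in all $|\cL|^2$ copies, an operation is faulty only if its gadget or an immediately preceding gadget is not good.
\end{lemma}
\begin{proof}
For each block and gadget, the decoder looks for an initial error, placed just after the transversal operation, and at most $f$ later elementary errors that together explain the outcomes. If possible, it takes the initial error to be a sum of at most $4f$ elementary errors. It corrects the final error of this explanation.

Suppose that the gadget is good, and add the explanation to the true errors. The sum flips no outcome, so no part of it leaves with the ancillas. One of the $2f+1$ cycles contains none of its at most $2f$ later errors. All ancillas present at the start of that cycle are released during it. So the error $\nu$ at its start is supported on $\cL\times\cL$. Whatever the input, the gadget therefore ends with a logical error $\nu$ plus at most $2f$ elementary errors.

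Suppose that the preceding gadgets are also good. After an idle gate or a CNOT, the initial error is the correctly propagated logical error $\nu_0$ plus at most $4f$ elementary errors. Since $\nu_0$ flips no outcome, the decoder's preferred choice is available. Then $\nu+\nu_0$ is a sum of at most $4f+4f+2f$ elementary errors, and $\nu=\nu_0$ by Lemma~\ref{lem:dist}.

In a $Z$ measurement the outcomes are flipped by $\nu_0$ and by at most $3f$ elementary errors. By Lemma~\ref{lem:dist}, the ancilla outcomes determine the sum of the latter, and the decoder removes it. After a preparation of $|0\rangle$ there is no initial $X$ error. The ancillas that should be in $|+\rangle$ then carry an unknown $Z$ error, but the resulting logical $Z$ error acts trivially on $|0\rangle$. The other basis is symmetric.
\end{proof}

The final noiseless decoder completes the schedule without faults, undoes $U$, and removes the remaining elementary errors as in a measurement.

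Let $s\le p^{-1/4}$. Then a gadget has at most $p^{-2/3}$ locations, and by (\ref{eq:count}) not being good has cost $p^{(f+1)/3}$. Each gadget has a bounded number of neighbors, independent of $f$. By ($*$), for every $K$ we can choose $f$ so that the simulated circuit has noise of strength $p^K$.

\subsection{A First Memory}
As in \cite{YK24}, we concatenate codes of increasing rate.
\begin{lemma}\label{lem:base}
For every $\alpha$ and all large $n$ there is a memory, given by a CSS circuit, with $k\ge(1-3p^{1/5})n$ and failure probability at most $Tn^{-\alpha}$ under noise of strength $p$. It measures at most $2p^{1/5}n$ qubits in any step.
\end{lemma}
\begin{proof}
Let $p_j=p^{2^j}$, and let $j^*$ be the largest $j$ with $1/p_j\le\sqrt n$. Then $p_{j^*}\le n^{-1/4}$. For $0\le j\le j^*$, level $j$ uses $\Delta=0$ and the largest $s\le p_j^{-1/4}$, and simulates the circuit of level $j+1$. The circuit of level $j^*+1$ is one idle qubit. We take $K=2$ for $j<j^*$ and $K=4\alpha+8$ for $j=j^*$.

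By induction, level $j\le j^*$ has noise of strength $p_j$. The idle qubit fails with probability at most $n^{-\alpha-2}$ per step, and all its copies share one set of faults. The fraction of ancillas at level $j$ is at most $2|\cA|/s\le p_j^{1/5}$. These fractions sum to at most $2p^{1/5}$, which bounds both the redundancy and the fraction of measured qubits. The construction has at most $\prod_jp_j^{-1/2}\le\sqrt n$ qubits. We use as many disjoint copies of it as fit into $n$ qubits.
\end{proof}

\section{Attaining the Bound}
We now replace the clean ancillas by qubits borrowed from other memories. These lenders store data of their own, so they cost only their redundancy.

\begin{theorem}\label{thm:rec}
For $0<\beta\le1/4$ and $p\le p_0(\beta)$,
\begin{equation}\label{eq:rec}
\delta(p)\le(2+O(\sqrt\beta))\,p\ell^2+p^{3\beta/4}\,\delta(p^{1-\beta/2}),
\end{equation}
where the implied constant is absolute.
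\end{theorem}
\begin{proof}
\emph{The circuit.} Take the largest $s\le p^{-\beta}$, so that $\kappa\le\beta\ell$, and let $\Delta=\lceil\sqrt\beta\,\ell\rceil$. The \emph{outer memory} is the memory of Lemma~\ref{lem:base} for strength $p^{10}$, on $N$ qubits. Replace each of its qubits by a \emph{group} of $M=\lceil\ell^4/(ps^2)\rceil$ blocks, which run the gadgets of Section~\ref{sec:CSS} in parallel. This simulates $M|\cL|^2$ copies of the outer memory. Put $G=Ms^2$. A group owns only the $M|\cL|^2=(1-o(1))G$ qubits in the positions $\cL\times\cL$.

The $b=Ms|\cA|$ ancillas that enter a group in one switch form a \emph{batch}. A batch that will be present during a transversal measurement is clean, as before. By Lemma~\ref{lem:base}, such batches need $O(p^2)NG$ qubits. All other batches are borrowed and are not measured.

In the unencoded picture nothing acts on a borrowed batch, except that a transversal CNOT also acts between the batches of two groups. We undo those CNOTs after the release. So the stay of a borrowed batch, which covers two switches and the time between them, is a loan. We surround each loan with the SM circuit of Section~\ref{sec:SM}, using fresh random bits.

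Each cycle starts at most two loans per group. The loan that contains the idle steps lasts $\Delta+O(\kappa)$ steps and has at most $G(\Delta+O(\kappa))$ locations. The other lasts $O(\kappa)$ steps and has $O(G\kappa)$ locations, including those of a second group in the case of a CNOT. Both satisfy (\ref{eq:loan}).

An SM circuit lasts $O(\ell)$ steps and borrows $b(1+2m)\le\lfloor p^{4\beta/5}G\rfloor$ qubits. A \emph{pool} consists of $\lfloor p^{4\beta/5}G\rfloor$ \emph{lenders}. Each lender is a Clifford memory on $N$ qubits for strength $p^{1-\beta/2}$, with redundancy arbitrarily close to $\delta(p^{1-\beta/2})$. The loans that start in one switch all use the same pool, and group $i$ borrows only the $i$th qubit of each lender. After its qubits are returned, each lender performs one step of its own circuit. It suffices to use $O(1/\sqrt\beta)$ pools in rotation. The noiseless encoder and decoder run the beginning and the end of this schedule, with clean ancillas of their own.

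\emph{Noise on the outer memory.} The errors $\e$ left by the loans determine the outcomes that clean ancillas would have shown. We compute these outcomes from the estimates $\widehat\e$ and use the decoder of Lemma~\ref{lem:sim}. By Theorem~\ref{thm:SM}, a tap fault spoils the estimate for one ancilla. This changes at most one outcome in each of two blocks, so we count it as one fault of the gadget that releases the ancilla. With the tap locations included, a gadget still has at most $p^{-2/3}$ locations.

We also declare a gadget not good if one of its $O(f)$ loans fails. The support of this event lies within a bounded distance of the gadget in the outer circuit, independent of $f$. By ($*$), for large enough constants $f$ and $K$, each copy of the outer memory has noise of strength $p^{10}$.

\emph{Noise on the lenders.} Fix a lender. One of its locations can be faulty for two reasons. The first is a fault in one of $\ell^{O(1)}$ physical locations: those of Theorem~\ref{thm:SM}, and those of the qubit between loans. Given the vectors $\ba_h$, these sets are disjoint for different locations of the lender. So this reason has strength $p'=p\ell^{O(1)}$. The second reason is the failure of a loan. By ($*$), it has strength $p^{4/\beta}$ if $K$ is large enough.

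Split $j$ given locations between the two reasons, in one of $2^j$ ways. If at least $\beta j/4$ of them have the second reason, the probability is at most $p^j$. Otherwise it is at most $(p')^{(1-\beta/4)j}$. So the lender has noise of strength
$$
2(p')^{1-\beta/4}\le p^{1-\beta/2}.
$$
Its set of faults is independent of its own random bits.

The number of outer copies and lenders does not depend on $N$. Choosing all of them with exponent $\alpha+1$ gives failure probability at most $Tn^{-\alpha}$ for large $n$. We take $N$ as large as $n$ permits, which leaves $o(n)$ qubits unused.

\emph{The rate.} The SM circuits started by a group in one cycle use
$$
(1+o(1))\,pG(\Delta+O(\kappa))\,\ell\le(1+O(\sqrt\beta))\,pG\Delta\ell
$$
clean qubits. By (\ref{eq:life}), each is in use for at most $2\ell+O(\Delta)$ steps. Cycles are at least $\Delta$ steps apart, so the clean qubits of at most $2\ell/\Delta+O(1)$ cycles are in use at once. Hence $(2+O(\sqrt\beta))\,p\ell^2G$ clean qubits per group suffice. The outer memory and the clean batches add $O(p^2)$ to the redundancy. The pools make up a fraction at most $p^{3\beta/4}$ of all qubits, and contribute the last term of (\ref{eq:rec}).
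\end{proof}

We can now finish the proof of Theorem~\ref{thm:main}. Fix $\beta$. If $\delta(p)=O(p^\gamma)$ with $0\le\gamma<1$, then (\ref{eq:rec}) gives
$$
\delta(p)\le(2+O(\sqrt\beta))\,p\ell^2+O(p^{\gamma+\beta/4}).
$$
We start from $\gamma=0$, which corresponds to lenders that store nothing. After finitely many rounds we reach $\gamma=1-\beta/8$. In the next round the last term is $o(p\ell^2)$. Letting $\beta\to0$ gives $\delta(p)\le(2+o(1))p\ell^2$. \qed

Known results turn this memory into a computer and remove the noiseless encoder and decoder.
\begin{corollary}
Under depolarizing noise, any Clifford+$T$ circuit of size polynomial in its width $k$ can be executed in polynomially many steps on $(1+(2+o(1))p\ell^2)\,k$ qubits, with an error that vanishes as $k\to\infty$.
\end{corollary}
\begin{proof}
We use two facts about the concatenated Steane code below its threshold. First, it executes circuits of polynomial size with polylogarithmic overhead and vanishing error \cite{AGP06}. Second, there are interface circuits that move one physical qubit into or out of the code and are correct except with probability $O(p)$, at every concatenation level \cite[Sec.~III]{CMH20}. Correctness depends only on the faults in the interface and its error correction, and an incorrect interface amounts to an arbitrary error on that qubit.

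Divide the data among memories of about $\sqrt k$ qubits each. Add a processor, encoded in the concatenated code, that can run the encoders and decoders of two memories. It takes $o(k)$ qubits. To apply a gate, move the physical qubits of at most two memories into the processor, decode, apply the gate, encode, and move them back. Preparation and final measurement are also done in the processor.

At its start and at its end, each memory then suffers additional independent faults of probability $O(p)$. This is the noise of $O(1)$ extra idle steps, which changes none of the estimates above. A large $\alpha$ and a union bound complete the proof.
\end{proof}
Conversely, Theorem~\ref{thm:upper} applies to every scheme that can execute long identity circuits on encoded data, as required in \cite{FMS22}. For such schemes this space overhead is optimal to leading order.

\section{Discussion}
The upper bound assumes perfect measurement outcomes, while the construction tolerates faulty ones. So at low noise, syndrome bit errors cost nothing to leading order, and degeneracy, non-Clifford gates, and adaptivity gain nothing. The loss against the quantum capacity comes from the time needed to spread and collect heavy checks.

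The constant $2$ refers to two-qubit gates and to a noise rate $p$ per qubit and step, with noiseless classical control. The construction is asymptotic and needs very small $p$. We have not determined the second-order term of $C(p)$, nor whether the bound for lattices is tight.

\begin{thebibliography}{99}
\bibitem{ALB14} A. Ashikhmin, C.-Y. Lai, and T. A. Brun, ``Robust quantum error syndrome extraction by classical coding,'' \emph{Proc. ISIT}, 2014.
\bibitem{Fuji14} Y. Fujiwara, ``Ability of stabilizer quantum error correction to protect itself from its own imperfection,'' \emph{Phys. Rev. A}, vol. 90, 062304, 2014.
\bibitem{ALB16} A. Ashikhmin, C.-Y. Lai, and T. A. Brun, ``Correction of data and syndrome errors by stabilizer codes,'' arXiv:1602.01545.
\bibitem{BDSW96} C. H. Bennett, D. P. DiVincenzo, J. A. Smolin, and W. K. Wootters, ``Mixed-state entanglement and quantum error correction,'' \emph{Phys. Rev. A}, vol. 54, 3824, 1996.
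\bibitem{LLS18} F. Leditzky, D. Leung, and G. Smith, ``Quantum and private capacities of low-noise channels,'' arXiv:1705.04335.
\bibitem{Got14} D. Gottesman, ``Fault-tolerant quantum computation with constant overhead,'' \emph{Quantum Inf. Comput.}, vol. 14, 2014.
\bibitem{FGL18} O. Fawzi, A. Grospellier, and A. Leverrier, ``Constant overhead quantum fault-tolerance with quantum expander codes,'' \emph{Proc. FOCS}, 2018.
\bibitem{FMS22} O. Fawzi, A. M\"uller-Hermes, and A. Shayeghi, ``A lower bound on the space overhead of fault-tolerant quantum computation,'' arXiv:2202.00119.
\bibitem{NCV24} A. K. Nayak, E. Chitambar, and L. R. Varshney, ``Reliable quantum memories with unreliable components,'' arXiv:2406.05599.
\bibitem{BHT26} K. Bharti, T. Haug, and A. Tanggara, ``Fault-tolerant quantum computation cannot be achieved with constant spacetime overhead,'' arXiv:2608.26272.
\bibitem{BHKT26} K. Bharti, T. Haug, D. Khu, and A. Tanggara, ``Single-shot error correction at optimal spacetime cost,'' arXiv:2610.03684.
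\bibitem{ABIN96} D. Aharonov, M. Ben-Or, R. Impagliazzo, and N. Nisan, ``Limitations of noisy reversible computation,'' arXiv:quant-ph/9611028.
\bibitem{DQSW19} D. Ding, Y. Quek, P. W. Shor, and M. M. Wilde, ``Entropy bound for the classical capacity of a quantum channel assisted by classical feedback,'' \emph{Proc. ISIT}, 2019.
\bibitem{BFS23} N. Baspin, O. Fawzi, and A. Shayeghi, ``A lower bound on the overhead of quantum error correction in low dimensions,'' arXiv:2302.04317.
\bibitem{Bar95} A. Barenco \emph{et al.}, ``Elementary gates for quantum computation,'' \emph{Phys. Rev. A}, vol. 52, 3457, 1995.
\bibitem{CPC18} J. Roffe, D. Headley, N. Chancellor, D. Horsman, and V. Kendon, ``Protecting quantum memories using coherent parity check codes,'' \emph{Quantum Sci. Technol.}, vol. 3, 035010, 2018.
\bibitem{Spi96} D. A. Spielman, ``Highly fault-tolerant parallel computation,'' \emph{Proc. FOCS}, 1996.
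\bibitem{JO19} T. Jochym-O'Connor, ``Fault-tolerant gates via homological product codes,'' \emph{Quantum}, vol. 3, 120, 2019.
\bibitem{AGP06} P. Aliferis, D. Gottesman, and J. Preskill, ``Quantum accuracy threshold for concatenated distance-3 codes,'' \emph{Quantum Inf. Comput.}, vol. 6, 2006.
\bibitem{YK24} H. Yamasaki and M. Koashi, ``Time-efficient constant-space-overhead fault-tolerant quantum computation,'' \emph{Nature Phys.}, vol. 20, 2024.
\bibitem{CMH20} M. Christandl and A. M\"uller-Hermes, ``Fault-tolerant coding for quantum communication,'' arXiv:2009.07161.
\end{thebibliography}

\end{document}
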